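\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\dD}{d_\Delta}

\title[Continuous extension for essential laminations]{Continuous extension of the leaves of essential laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the leaves of every essential lamination of a closed hyperbolic $3$-manifold extend continuously to the sphere at infinity. For genuine laminations, and for foliations with two-sided branching, we prove more: the hyperbolic geodesic between two points of a leaf stays uniformly close to the geodesic joining them inside the leaf.
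\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be an essential lamination of a closed hyperbolic $3$-manifold $M$, for instance a Reebless foliation. The leaves of its lift $\widetilde\Lambda$ to $\HH^3$ are properly embedded planes \cite{GO}, and they carry continuously varying hyperbolic metrics \cite{Can}. So each leaf $L$ has a circle at infinity $S^1(L)$. One says that $\Lambda$ has the \emph{continuous extension property} if every inclusion $L\to\HH^3$ extends to a continuous map $L\cup S^1(L)\to\HH^3\cup S^2_\infty$.

For a uniform foliation the circles $S^1(L)$ are all identified with one universal circle, whose dynamics is studied by Fenley and Potrie in \cite{FP1}. In general leaves diverge and branch. How their circles relate to $S^2_\infty$ is then a well known problem, see \cite[Question 10.2]{Ca2}. We prove:

\begin{teo}\label{t.ext}
Every essential lamination of a closed hyperbolic $3$-manifold has the continuous extension property. In particular, the limit set of every leaf is locally connected.
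\end{teo}

Cannon and Thurston \cite{CT} proved this for fibrations, and Thurston \cite{Th} for uniform foliations. Fenley proved it for foliations almost transverse to a quasigeodesic pseudo-Anosov flow, which includes finite depth foliations \cite{Fen1}. He also proved it for foliations that are $\RR$-covered or have one-sided branching \cite{Fen2}. For recent refinements see \cite{FLT,Buc}. All these proofs rest on a pseudo-Anosov structure. Our argument assumes none, and it applies to laminations that do not extend to foliations.

Recall that $\Lambda$ is \emph{genuine} if some complementary region is not an $I$-bundle. Theorem \ref{t.ext} follows from \cite{Fen2} and our main result:

\begin{teo}\label{t.main}
Let $\Lambda$ be a genuine lamination, or a Reebless foliation with two-sided branching, of a closed hyperbolic $3$-manifold. There is $R_0>0$ with the following property. For every leaf $L$ of $\widetilde\Lambda$ and all $x,y\in L$, the geodesic of $\HH^3$ from $x$ to $y$ lies in the $R_0$-neighborhood of the geodesic of $L$ from $x$ to $y$.
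\end{teo}

No tightness, minimality or transverse orientability is assumed. In particular the leaves are uniformly quasiconvex, although they need not be quasi-isometrically embedded. For a closed leaf this is the theorem of Thurston and Bonahon \cite{Bon} that an incompressible surface other than a virtual fiber is quasi-Fuchsian. For the weak foliations of an Anosov flow it gives Fenley's theorem \cite{Fen3} that non-$\RR$-covered flows are quasigeodesic.

Here is the plan. If Theorem \ref{t.main} fails, there are loops made of a leaf geodesic and a short path which bound disks of exponentially large area. We rule these disks by leaf geodesics, in the spirit of Mitra's ladders \cite{Mi} (\S\ref{s.disks}). Two such disks can cross only rarely, since a crossing must run into the short part of the boundary (\S\ref{s.count}). This adapts the intersection number argument of Bonahon \cite{Bon}; we carry out the count with the rapid decay property of $\pi_1(M)$. In the limit we get a lamination transverse to $\Lambda$, of the kind studied by Calegari \cite{Ca3}. Guts or branching force it to contain a closed leaf geodesic (\S\ref{s.walls}). Finally, too much area would spiral onto that geodesic (\S\ref{s.proof}).

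\section{Preliminaries}

Write $G=\pi_1(M)$, $d$ for the distance in $\HH^3$, and $d_F$ for the distance in a leaf $F$. Both theorems are unaffected by finite covers, isotopies and uniformly quasi-isometric changes of the leaf metrics. So we assume that $M$ is orientable and that the leaves are smooth \cite{Ca1} and hyperbolic.

\subsection{Guts and slabs}\label{ss.guts}

We refer to \cite{GO,GK,JS} for the facts used here. Fill in with leaves every complementary region that is an $I$-bundle. Finitely many regions remain. Thicken each boundary leaf to an interval of parallel leaves.

In the remaining regions take the maximal $I$-bundle, and discard its components over compact annuli and M\"obius bands. The closure $N$ of the rest is compact and is called the \emph{guts}. It is nonempty exactly when $\Lambda$ is genuine. It meets the $I$-bundle in essential vertical annuli. Lifts of components of the $I$-bundle will be called \emph{slabs}, and lifts of these annuli \emph{strips}. By maximality, the lifted guts $\widetilde N$ contain no \emph{product disk}, that is, no rectangle with two opposite sides in distinct leaves and the other two crossing distinct strips. A slab joins two distinct leaves, and two leaves are joined by at most one slab.

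Isotope the $I$-bundle so that it meets the boundary leaves in subsurfaces with geodesic boundary. This pinches the annular components of $N\cap\Lambda$ to circles. Foliate the $I$-bundle by parallel copies of its base. On each copy, interpolate linearly between the two boundary metrics and uniformize, keeping the boundary geodesic. The two boundary metrics are asymptotic outside a compact set. So the result is continuous, and the projections along the fibers are uniformly bi-Lipschitz.

From now on, leaves are taken in $\HH^3$ and are of two kinds. The \emph{full} leaves are those of $\widetilde\Lambda$. The \emph{partial} leaves fill the slabs; they are proper convex subsets of $\HH^2$ bounded by periodic geodesics. A \emph{transversal} is an arc transverse to the leaves. It meets each leaf at most once. Fix $\eps_0>0$ so that every ball of radius $10\eps_0$ lies in a chart which meets each leaf in at most one plaque. We shall use the following form of continuity:
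\begin{equation}\label{e.cont}
\begin{array}{l}
\text{given $\rho,\eta$ there is $\eta'$ such that, if $x,z$ lie in a leaf $F$ with $d_F(x,z)\le\rho$}\\
\text{and $L$ is a full leaf with $d(x,L)\le\eta'$, then $d(z,L)<\eta$.}
\end{array}
\end{equation}

Leaf geodesics contained in $\widetilde N\cap\widetilde\Lambda$, and boundary geodesics of partial leaves, are uniform quasigeodesics of $\HH^3$. Indeed, they lie in lifts of finitely many compact $\pi_1$-injective subsurfaces. By tameness and the covering theorem \cite{Ag,CG,Cy}, the group of such a subsurface is quasiconvex unless it is a virtual fiber. Suppose it were one, with lift $F$ in the boundary of the complementary region $U$. The boundary leaf of $U$ that separates $F$ from a parallel translate of $F$ would be invariant under the same surface group. Then $U$ would cover an $I$-bundle, which is excluded.

\subsection{Directions in nearby leaves}

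A \emph{marker} is a band $[0,1]\times[0,\infty)\to\HH^3$ whose vertical arcs are transversals of length less than $\eps_0$, and which meets full leaves in horizontal geodesic rays. The following is the Leaf Pocket Theorem of Thurston, in the version for laminations due to Calegari and Dunfield \cite[\S5]{CD}.

\begin{teo}\label{t.pocket}
Let $F$ be a full leaf, and choose a side on which full leaves accumulate on $F$. The endpoints of the markers that start on $F$ and reach other full leaves on that side are dense in $S^1(F)$.
\end{teo}

The side is not mentioned in the statement in \cite{CD}, but their proof gives both; compare \cite[\S2]{FP2}. Their markers spiral along closed leaf geodesics, and on either side of such a curve the holonomy in one of its two directions maps a short transversal into itself.

\begin{lemma}\label{l.dir}
For each $\delta>0$ there are $\eps,\rho>0$ with the following property. Let $F,F'$ be leaves on a common transversal, $z,y\in F$ and $z',y'\in F'$. If $d(z,z')\le\eps$, $d(y,y')\le\eps_0$ and $d_F(z,y)\ge\rho$, then the initial vectors of the leaf geodesics $[z,y]$ and $[z',y']$ are $\delta$-close.
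\end{lemma}

\begin{proof}
Suppose first that $F$ and $F'$ meet the same closed slab. The projection along its fibers is uniformly bi-Lipschitz, and is almost isometric on a large ball about $z$. So the claim follows from the Morse lemma.

In general we may cut the transversal at two boundary leaves and assume that $F,F'$ are full. By compactness we may work near a fixed point $z_0$. Cutting once more, we assume that $F,F'$ lie on one side of the leaf of $z_0$. Choose finitely many markers on that side whose directions from $z_0$ are $\delta/10$-dense. For small $\eps$ they all meet $F$ and $F'$, in nearly the same directions.

Join $y$ to $y'$ by a short arc between the two leaves. If it meets a marker, then $y$ and $y'$ share plaques with points far out on that marker, and we are done. Otherwise, note that two consecutive markers, joined near $z_0$, form a proper band that separates the region between $F$ and $F'$. Hence $y$ and $y'$ lie in corresponding sectors.
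\end{proof}

\subsection{Non-separated leaves}

Two distinct full leaves are \emph{non-separated} if some sequence of leaves converges to both. A foliation has \emph{two-sided branching} if there are non-separated pairs approached from each of the two sides.

\begin{lemma}\label{l.nonsep}
\begin{enumerate}[label=\upshape(\alph*)]
\item Given $\rho,\eta$ there is $f$ with the following property. Let $x,y$ lie in a leaf $F$, with $d(x,y)\le\rho$ and $d_F(x,y)\ge f$. Then there are non-separated leaves $A,B$ and transversals of length at most $\eta$, from $x$ to $A$ and from $y$ to $B$, which cross the same leaves except at their final points.
\item If $A,B$ are non-separated, the points within $\rho$ of both lie within distance $C(\rho)$ of one geodesic of $\HH^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a sequence with $d_F(x,y)\to\infty$ and translate it so that $x$ and $y$ converge. If the limits were in one leaf, $d_F(x,y)$ would stay bounded. This is what happens if all the leaves $F$ lie in one closed slab. So the limits lie in non-separated leaves, and the claim follows.

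(b) Two charts determine at most two non-separated pairs. So only finitely many pairs meet a given compact set. It follows that the pairs at distance at most $2\rho$ form finitely many orbits, and that the stabilizer of such a pair acts cocompactly on the set in question.

It remains to see that this stabilizer is cyclic or trivial. Take transversals $a_t,b_t$ through the approximating leaves, ending on $A$ and $B$. The leaf distance from $a_t$ to $b_t$ tends to infinity. By Lemma \ref{l.dir} the direction from $a_t$ to $b_t$ converges to a point of $S^1(A)$, which does not depend on the transversals. A group acting freely and properly on $\HH^2$, preserving orientation and fixing an ideal point, is cyclic or trivial.
\end{proof}

\subsection{Rapid decay}

Hyperbolic groups have the rapid decay property \cite{Jol,dlH}: there are $C,s$ such that $\|u*v\|_2^2\le Cr^s\|u\|_2^2\|v\|_2^2$ whenever $v$ is supported in the ball of radius $r\ge1$ about the identity. Apply this to indicator functions and use the Cauchy--Schwarz inequality. For finite sets $P,Q\subset G$, with $Q$ in any ball of radius $r$, we get
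\begin{equation}\label{e.rd}
|PQ^{-1}|\ \ge\ \frac{|P|\,|Q|}{Cr^s}.
\end{equation}

\section{Spanning disks}\label{s.disks}

The \emph{defect} of a leaf geodesic segment $\gamma$ is the largest distance to $\gamma$ from a point of the hyperbolic geodesic with the same endpoints. In \S\S\ref{s.disks}--\ref{s.walls} we assume given a sequence of segments $\gamma$ whose defects $R$ tend to infinity. We may take them in full leaves $L$ that are not boundary leaves. We omit the index of the sequence, and constants never depend on it.

Let $p$ be a point realizing the defect. Follow the hyperbolic geodesic from $p$ for distance $2R$ in each direction, or to its end. Join the two points reached to nearest points of $\gamma$, and replace $\gamma$ by the segment between those. Then $\gamma$ and the two connecting arcs avoid the open ball $B(p,R)$.

Approximate the resulting path between the ends of $\gamma$, within distance $1$, by a path $\sigma$ made of $n\asymp R$ segments of diameter at most $\eps_0$. Each segment is a transversal, a leaf geodesic, or an arc in $\widetilde N$.

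\subsection{Disks without folds}

\begin{lemma}\label{l.disk}
The loop $\sigma\cup\gamma$ bounds a singular disk $\Delta\to\HH^3$ divided into $O(n)$ pieces, with $O(n)$ sides in all, of the following kinds.
\begin{itemize}
\item \emph{Bands}: continuous families of leaf geodesics, called \emph{chords}, joining two transversals of diameter at most $\eps_0$.
\item \emph{Polygons}: each is mapped into one leaf, and is triangulated by geodesic triangles.
\item \emph{Gut pieces}: their images lie within bounded distance of $O(n)$ geodesic segments of $\HH^3$. Their sides lie in $\sigma$, or are transversals in strips, or are \emph{frozen segments}. A frozen segment is a leaf geodesic in $\widetilde N\cap\widetilde\Lambda$ or in the boundary of a partial leaf.
\end{itemize}
Chords in non-boundary full leaves have both ends on $\sigma$. Moreover, let $[x,y]$ and $[x',y']$ be sides of a polygon, with $x,y,x',y'$ in cyclic order, whose bands leave the polygon through the same leaves. Then
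\begin{equation}\label{e.fold}
d_F(x,y)+d_F(x',y')\le d_F(y,x')+d_F(y',x).
\end{equation}
\end{lemma}

\begin{proof}
\emph{The gut pieces.} Put a spanning disk in general position with respect to $\widetilde\Lambda$. The arcs in which it meets full leaves form parallel families, with ends running along transversal segments of $\sigma$. Each extremal region of the disk contains a vertex of $\sigma$. So there are $O(n)$ families, and they leave $O(n)$ regions with $O(n)$ sides. Each region can be pushed into a leaf or into a closed complementary region. A gap inside a parallel family has both ends in the same slab, and we push it into that slab.

Let $P$ be a region lying in a complementary region. If two sides of $P$ are in the same leaf, split $P$ along an arc joining them, pushed into that leaf. So we may assume that the sides are geodesics in distinct leaves. Each side crosses each strip at most once. Cut $P$ along arcs in the strips, and call the parts lying in $\widetilde N$ gut pieces.

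The dual graph of this cutting is a tree, and its extremal vertices meet $\sigma$. A gut piece of valence two that misses $\sigma$ would be a product disk. So there are $O(n)$ pieces in all. Replace each cutting arc by transversals and one segment in the boundary of a partial leaf. The sides of the gut pieces are now uniform quasigeodesics, by \S\ref{ss.guts}. So we can fill each gut piece by geodesic triangles of $\HH^3$ and a bounded homotopy. We keep these pieces fixed.

\emph{The rest.} The remainder of the disk maps into the union of the leaves. General position divides it into bands and polygons, which we straighten inside the convex leaves. Let $T$ bound the total length of the chords in any leaf that contains no polygon.

Consider all such divisions with the same boundary and the same bound $T$, erasing polygons that only separate two parts of one band. By Euler characteristic they have $O(n)$ pieces, and hence finitely many combinatorial types. They form a compact set, because the bound $T$ keeps the ends of a limit of chords in one leaf. (Limits of polygons are still disks. A loop in one leaf cannot surround a gut piece, since such a piece has sides in different leaves and the chords just beyond them run to $\sigma$.)

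Minimize the integral of the total chord length, with respect to the measure on leaves given by arclength on the transversal boundary arcs. If \eqref{e.fold} failed, we could exchange the ends of the two bands over a short interval of leaves. This creates one new polygon, respects the bound $T$, and lowers the integral.
\end{proof}

\subsection{Continuation of chords}

Call the sides and the diagonals of the polygons \emph{edges}. Let $E$ be the set consisting of:
\begin{itemize}
\item the vertices of $\sigma$ and of all pieces, and the centers of the triangles;
\item for each ordered pair of edges, the first and the last point of the first edge that lie within $\eps_0$ of the second.
\end{itemize}
Thus $|E|=O(n^2)$.

Let $z$ be a point of a chord, far from $E$. We \emph{continue} the chord near $z$, in either transverse direction, as follows. Inside a band we follow the family. In a triangle, a point of one side that is far from the center is very close to exactly one other side, and we pass to that side. If this brings us across a polygon to a band on the other side of its leaf, we go on. Otherwise the continuation \emph{stops}.

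\begin{lemma}\label{l.cont}
For each $\delta>0$ there are $\eps,\rho$ with the following property. If $d(z,E)\ge\rho$, the continuation stays $\delta$-close to the original chord near $z$ as long as its leaf is within $\eps$ of $z$. It is reversible, and locally independent of $z$. It can stop only at $\gamma$ or at an \emph{obstacle}. An obstacle is a frozen segment, or a chord in a boundary leaf whose band lies in a slab different from the one we arrived through.
\end{lemma}

\begin{proof}
Inside one band, apply Lemma \ref{l.dir} to both ends of the chord. We must check that errors do not accumulate.

Let $\ell_1$ be the first edge met, and let $\ell'$ be a later edge passing within $\eps_0/2$ of $z$. By the definition of $E$, the edge $\ell_1$ has points within $\eps_0$ of $\ell'$ far away on both sides of $z$. By Lemma \ref{l.dir}, $\ell'$ is $\delta/3$-close to $\ell_1$ near $z$. The next edge is obtained from $\ell'$ by crossing one band or one triangle, so it again passes within $\eps_0/2$ of $z$. Induction gives the estimate.

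Suppose that we cross a polygon from a side $[x,y]$ to a side $[x',y']$, in cyclic order. Seen from $z$, the points $x,y'$ are far away in nearly one direction, and $y,x'$ in nearly the opposite one. So \eqref{e.fold} fails, and the two sides do not bound bands that leave through the same leaves. The remaining possibilities are those listed.
\end{proof}

Two sides of a polygon that belong to different slabs can fellow travel only along one boundary geodesic of those slabs. Call a point \emph{exceptional at scale $\rho$} if it lies within $\rho$ of one of the following:
\begin{itemize}
\item the set $E$, or a gut piece;
\item one of these $O(n^2)$ boundary geodesics;
\item both leaves of a non-separated pair whose two leaves contain chords.
\end{itemize}
There are $O(n^2)$ such pairs, since two transversals determine at most two. By Lemma \ref{l.nonsep}(b),
\begin{equation}\label{e.exc}
\text{the exceptional points in $B(p,r)$ are covered by $C_\rho n^2r$ unit balls.}
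\end{equation}
In each statement below, \emph{regular} means not exceptional at a scale that is large in terms of the other constants of that statement.

Near a regular point the continuation meets no obstacle. So $\Delta$ is a uniformly controlled sheet there, ruled by chords and bounded only by $\gamma$. We identify regular points inside polygons with nearby points on chords.

Fix $\eps_1<1$ smaller than the size of these sheets. Let $\dD(a,b)$ be the least number of connected open subsets of $\Delta$, with images of diameter less than $\eps_1$, in a chain from $a$ to $b$. Then $d\le\dD$. Fix a \emph{net}: a maximal $3$-separated subset of the union of the bands and polygons. A $\dD$-ball of given radius about a regular point contains boundedly many net points. By Lemma \ref{l.dir}, each band and each triangle contributes boundedly many net points to a unit ball of $\HH^3$. So
\begin{equation}\label{e.mult}
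\text{a unit ball of $\HH^3$ contains the images of at most $Cn$ net points.}
\end{equation}

\begin{lemma}\label{l.neck}
Given $\rho,\eta$ there is $f$ with the following property. Let $x,y$ be regular points on chords in one leaf $F$, with $d(x,y)\le\rho$ and $d_F(x,y)\ge f$. Then
\begin{enumerate}[label=\upshape(\alph*)]
\item one of $x,y$ is within $\dD$-distance $2$ of $\gamma$;
\item $d(x,L)\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. Take $A,B$ from Lemma \ref{l.nonsep}(a), and continue the chords at $x$ and $y$ towards them. They cannot both arrive, because $x$ is regular. So one of them is stopped by $\gamma$, which gives (a).

If the chord at $x$ is stopped, (b) is clear. Otherwise $A$ contains a chord. Then $L\ne B$, again because $x$ is regular. So $L$ meets both transversals, which gives (b).
\end{proof}

The \emph{upper side} of a full leaf is the side that does not contain $L$; both sides of $L$ are upper. If a slab joins $F_0$ to $F_1$ and $F_0$ separates $L$ from $F_1$, the upper side of its partial leaves is the one facing $F_1$. Other partial leaves have no upper side. An \emph{upper chord} is a chord together with an upper side.

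Continuing an upper chord upward gives upper chords, and never meets $\gamma$. After a full step of Lemma \ref{l.cont} we are at a definite distance from $L$. A path in $\Delta$ is \emph{rising} if it lies in upper chords and its leaf only moves upward. It has \emph{margin $\eta$} if it stays at distance more than $\eta$ from $L$.

\subsection{The core}

Fix $K\ge10$. A \emph{cut} is a path in $\Delta$ with both ends on $\gamma$ and $\dD$-diameter at most $3K$. A point is \emph{behind} a cut if every path from it to $\sigma$ meets the cut. Let $D_a$ be the set of points that are not behind any cut at $\dD$-distance more than $a$ from it. The \emph{core} is $\cC=\cC_K=D_{4K}$. A point is \emph{$K$-thick} if its $\dD$-distance to $\gamma$ exceeds $K$.

\begin{lemma}\label{l.core}
\begin{enumerate}[label=\upshape(\alph*)]
\item The $j$-neighborhood of $\cC$ lies in $D_{j+7K}$, and $D_a$ lies in the $(a+3K)$-neighborhood of $\cC$.
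\item Every regular point of $\cC$ is within distance $11K$ of a $K$-thick point.
\item Far enough in the sequence, at least $ce^{R/2}$ net points lie within distance $3$ of $\cC$ and have image in $B(p,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim is clear. For the second, let $z\in D_a\setminus\cC$. Then $z$ is behind a cut $\beta_1$ at distance more than $4K$. If a point of $\beta_1$ is not in $\cC$, it is behind a cut $\beta_2$ at distance more than $4K$. Then $\beta_1$ and $z$ are behind $\beta_2$, and $z$ is farther from $\beta_2$ than from $\beta_1$. All cuts obtained in this way are within $a$ of $z$, so the process stops at a cut contained in $\cC$.

(b) Suppose this fails at $z$. Let $y\in\gamma$ be within $K$ of $z$. The frontier of the ball of radius $10K$ about $z$ separates $y$ from $\sigma$. So it contains a connected set meeting both components of $\gamma\setminus\{y\}$. All points of this set are within $K$ of $\gamma$, so one of them is within $K+1$ of both components. This gives a cut at distance more than $4K$ from $z$, with $z$ behind it.

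(c) Project $\HH^3$ to a half-plane of $\HH^2$, taking the quotient by the rotations about the hyperbolic geodesic through $p$. The boundary of $\Delta$ winds once around the points of the half-disk of radius $R/2-3$ about $p$, apart from a bounded strip along its diameter.

Let $\Delta_0$ be the component of the preimage of $B(p,R/2)$ that contains the middle of $\sigma$. The other components have degree zero over those points, so $\Delta_0$ covers them. Hence its image meets $ce^{R/2}$ disjoint unit balls. By \eqref{e.exc}, few of these meet gut pieces. Finally, $\Delta_0$ meets $\sigma$ and misses all cuts, so $\Delta_0\subset\cC$.
\end{proof}

\begin{lemma}\label{l.confine}
Given $K,a,\eta$ there is $a'$ such that every rising path of regular points with margin $\eta$ that starts in $D_a$ stays in $D_{a'}$.
\end{lemma}

\begin{proof}
Suppose that the path reaches a point $w$ behind a cut $\beta$, at distance more than $a'$. Earlier it passes through a point $z$ within $a+1$ of $\beta$. Continuing upward by a bounded amount, we may assume that $w$ is in a non-boundary full leaf. Its chord ends on $\sigma$, so it meets $\beta$ at points $x,y$ on both sides of $w$.

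If $a'$ is large, Lemma \ref{l.neck}(b) shows that $d(x,L)$ is as small as we like. The leaf of $z$ lies between $L$ and the leaf of $x$. So continuing downward from $x$ gives a point $\hat x$ in the leaf of $z$, with $d(\hat x,L)$ also as small as we like.

The distance $d(z,\hat x)$ is bounded and $d(z,L)>\eta$. By Lemma \ref{l.neck}(b), the leaf distance from $z$ to $\hat x$ is bounded independently of $a'$. Now \eqref{e.cont} gives $d(z,L)<\eta$, a contradiction.
\end{proof}

A leaf geodesic is \emph{$f$-proper}, for an increasing function $f$, if $d_F(x,y)\le f(d(x,y))$ for any two of its points.

\begin{lemma}\label{l.proper}
Suppose that all the segments $\gamma$ are $f$-proper. Given $K$ there is $a$ such that, for every $j$, each regular point within $j$ of $\cC$ lies in $D_a$.
\end{lemma}

\begin{proof}
Suppose that such a point $w$ is behind a cut $\beta$ at distance more than $a$. By Lemma \ref{l.core}(a), $\beta$ is within $j+7K$ of $w$, so it consists of regular points. Moving $w$ a bounded amount, we assume that its chord ends on $\sigma$.

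Fix a large $b$, and take $a\gg b$. On each side of $w$, take the first point of the chord at distance $b$ from $\beta$. By Lemma \ref{l.neck}(a), one of these two points is within $2$ of $\gamma$. So $\gamma$ has a point behind $\beta$ at distance at least $b-2$. That point lies between two points of $\beta\cap\gamma$, which are within $3K$ of each other. For large $b$ this contradicts $f$-properness.
\end{proof}

\section{Limits of disks do not cross}\label{s.count}

Fix a non-principal ultrafilter on the sequence. All limits are taken along it.

Fix $K$. Let $S(t)$ be the set of net points within distance $3$ of $\cC_K$ whose image lies in $B(p,t)$. Choose $r_0\ge R$ maximizing $|S(t)|/t^{s+2}$ over $t\ge R$, where $s$ is as in \eqref{e.rd}. Put $r=r_0+\sqrt{r_0}$ and $S=S(r)$. By Lemma \ref{l.core}(c) and maximality, for all $k$ and $j$,
\begin{equation}\label{e.size}
\frac{|S|}{n^kr^{s+2}}\to\infty,\qquad \frac{|S(r+j)\setminus S(r-j)|}{|S|}\to0 .
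\end{equation}

A set of net points is \emph{negligible} if its size divided by $|S|$ tends to $0$. ``Almost all'' means all but a negligible set. Let $\cN_j$ be the set of net points within $j$ of $\cC$ whose image lies in $B(p,r)$. By \eqref{e.exc}, \eqref{e.mult} and \eqref{e.size}, almost all points of $\cN_j$ are regular, at any fixed scale. By Lemma \ref{l.core}(a), for each fixed $b$,
\begin{equation}\label{e.upper}
\lim\ \frac{\#\{\text{net points of $D_a$ with image in $B(p,r+b)$}\}}{|S|}\ \le\ C_{K,a},
\end{equation}
and the constant does not depend on $b$.

From now on, unit vectors tangent to leaves come with a choice of upper side. Such a vector $v$ is \emph{$K$-popular} if every neighborhood $O$ of $v$ has the following property: for some $j$, a non-negligible set of points of $\cN_j$ lie within distance $3$ of a point where an upper chord is tangent to a $G$-translate of $O$. Let $X$ be the closure of the set of vectors that are $K$-popular for some $K$.

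The set $X$ is invariant under $G$ and under the leafwise geodesic flow. By compactness of $M$, for any $j,b,\delta$ and almost every point of $\cN_j$, all upper chords within distance $b$ of that point are $\delta$-close to $X$ there.

\begin{prop}\label{p.cross}
Two geodesics of $X$ in the same leaf and with the same upper side do not cross.
\end{prop}

\begin{proof}
Suppose that they cross at a point $z$. Both are limits of chords that continue upward. So if their leaf is a boundary leaf below a slab, they lie in the same slab. Choose a leaf $F$ slightly above $z$.

By popularity and Lemma \ref{l.cont}, there are $K,K',j,c$ with the following property. For most disks $\Delta$ of the sequence there are at least $c|S|$ pairs $(g,\ell)$, where $g\in G$ and $\ell$ is an upper chord, such that $g^{-1}\ell\subset F$ is close to the first geodesic near $z$, at a regular point near $\cN_j$. The same holds for the second geodesic and $K'$.

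For the second geodesic we use one fixed disk $\Delta'$, whose data we mark with primes. For the first we use disks $\Delta$ much later in the sequence. The constants $C$ below depend on neither disk.

\emph{There are many crossings.} Let $Q'$ be the set of elements $g'$ that occur for $\Delta'$. It lies in a ball of radius $Cr'$, and $|Q'|\ge |S'|/(Cn')$ by \eqref{e.mult}. Let $Q_i$ be the set of elements $g$ that occur at least $i$ times for $\Delta$.

If $k\in Q_iQ'^{-1}$, then $i$ different chords of $\Delta$, in one leaf, cross one chord of $k\Delta'$ at a definite angle. For each $k$ we select such a configuration with $i$ maximal. By \eqref{e.rd}, the number of selected crossings is
\begin{equation}\label{e.many}
\sum_i|Q_iQ'^{-1}|\ \ge\ \frac{|S|\,|S'|}{Cn'r'^s}.
\end{equation}

\emph{Following a crossing upward.} Let $\ell\subset\Delta$ and $\ell'\subset k\Delta'$ be crossing chords. Their \emph{overlap} is the arc of $\ell$ within leaf distance $1$ of $\ell'$. Fix a large scale $\rho$. Suppose that the overlap contains no point that is exceptional for $\Delta$ at scale $\rho$, and no point within $\rho$ of $kE'$.

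Then Lemma \ref{l.cont} applies to both chords along the overlap and somewhat beyond its ends. They continue upward through the same leaves, and they still cross. They never meet $\gamma$ or $k\gamma'$. Nor does $\ell'$ meet an obstacle. Indeed, the obstacle would follow $\ell'$ along the whole overlap and so be crossed by $\ell$. But there $\ell$ lies in a slab whose interior the obstacle avoids.

Since the disks are compact, there is a first moment when the overlap contains a point $w$ of one of the two excluded kinds. Let $w'\in\Delta'$ be the nearby point of the other chord.

Now go back from $w$. Continue both chords downward by one step of Lemma \ref{l.cont}. They are then at distance at most $1+2\delta$ from each other. By convexity, a bounded move along $\ell$ towards the crossing returns us to the overlap. Repeat this until the initial leaf is reached, at bounded distance from the initial crossing.

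Read in reverse, this is a rising path ending at $w$. After a bounded initial part it has a definite margin. By Lemma \ref{l.confine}, $w\in D_a$ for a constant $a$, provided that $\rho$ was chosen large enough.

The downward procedure also shows that $k$ and the sheets through $w$ and $w'$ determine the initial pair of chords. So only boundedly many selected crossings give the same $k$ and the same net points near $w$ and $w'$. Moreover, those two net points determine $k$ up to bounded ambiguity.

\emph{There are few crossings.} The point $w$ has image in $B(p,r+b)$, with $b$ depending only on $\Delta'$. The exceptional $w$ form a negligible set, and $\Delta'$ is fixed. So they account for $o(|S|)$ crossings.

In the other case $w'$ is near $E'$. By \eqref{e.mult} this leaves at most $Cn'^3$ choices for $w'$. By \eqref{e.upper} there are at most $C|S|$ choices for $w$.

Comparing with \eqref{e.many} and letting $\Delta$ go to infinity, we get $|S'|\le Cn'^4r'^s$. This contradicts \eqref{e.size} if $\Delta'$ is far enough in the sequence.
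\end{proof}

\section{Walls}\label{s.walls}

A \emph{wall} $W$ is a continuous family of complete leaf geodesics $W_t$, called its \emph{horizontals}. The parameter $t$ ranges over the leaves $I(W)$ of an open transversal, which is oriented upward. We require:
\begin{itemize}
\item[(W1)] For each $\delta$ and each $z\in W$, the family continues in both directions until its leaf is at distance $\eps(\delta)$ from $z$, and up to there it stays $\delta$-close near $z$.
\item[(W2)] All horizontals are $f$-proper.
\end{itemize}
Here $\eps(\delta)$ comes from Lemma \ref{l.cont}, and $f$ from Lemma \ref{l.neck} with a fixed small $\eta$. Distances in a wall are defined like $\dD$. With convergence on compact pieces, the space of pointed walls is compact modulo $G$.

\begin{lemma}\label{l.unbounded}
The horizontals of $W$ that meet a given compact set have parameters in a compact part of $I(W)$. The part of $W$ above a given horizontal does not lie within bounded distance of a horizontal, or of a geodesic of $\HH^3$.
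\end{lemma}

\begin{proof}
The first claim follows from (W1). For the second, suppose that this part lies near a line $\alpha$ of one of the two kinds. By (W2), each of its horizontals projects to $\alpha$ by a coarse embedding of $\RR$ in $\RR$, with uniform control. Such a map is coarsely onto. So all these horizontals meet one compact set, contradicting the first claim.
\end{proof}

Call a wall \emph{popular} if each of its compact pieces can be approximated arbitrarily well in the following sense. For some $K$ and $j$, a non-negligible set of points of $\cN_j$ lie in patches of $\Delta$ that consist of upper chords and are close to $G$-translates of the piece. Limits of popular walls are popular, and their horizontals lie in $X$.

\begin{lemma}\label{l.exist}
There is a popular wall.
\end{lemma}

\begin{proof}
By Lemma \ref{l.core}(b), for each $K$ a non-negligible set of net points are regular and $(K-3)$-thick. Each of them is at bounded distance from an upper chord in a full leaf. Up to error $1/K$ and up to $G$, the balls of radius $K/2$ about them have finitely many shapes. So one shape occurs non-negligibly.

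Let $K\to\infty$ and take a limit of these shapes. It satisfies (W1) by Lemma \ref{l.cont} and (W2) by Lemma \ref{l.neck}(a). Two points of one horizontal continue into the same leaves. They cannot reach non-separated leaves, by (W2). They cannot enter different slabs, because the chord between them would meet a gut piece.

So the limit is a wall, and its part above some horizontal $W_t$ is popular. By Lemma \ref{l.unbounded}, that part has points arbitrarily far from $W_t$. A limit based at such points is a popular wall.
\end{proof}

In the rest of this section, $\cW$ is a minimal nonempty closed $G$-invariant family of popular walls. For a leaf $F$ with a chosen upper side, let $\lambda_F$ be the set of their horizontals in $F$. By Proposition \ref{p.cross} it is a geodesic lamination. A horizontal is \emph{closed} if a nontrivial element of $G$ preserves it.

\subsection{Complementary regions}

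\begin{lemma}\label{l.polygons}
Suppose that $\cW$ has no closed horizontal. Regard a leaf $F$ with $\lambda_F\neq\emptyset$ as a convex subset of $\HH^2$. Then each component of $\HH^2\setminus\lambda_F$ is a finite ideal polygon.

These polygons vary in continuous families over open transversals. There are finitely many families modulo $G$, and each has a cyclic stabilizer that acts freely and cocompactly on its transversal.
\end{lemma}

\begin{proof}
A horizontal in a closed slab that comes close to a strip is nearly parallel to a periodic boundary geodesic. Since $\cW$ is closed, this cannot happen arbitrarily closely. By (W1), the walls then stay at a definite distance from $\widetilde N$. So they have a uniform neighborhood in which the leaves form an ordinary foliation. In that neighborhood $\lambda_F$ varies continuously with $F$, by (W1) and the closedness of $\cW$.

Let $\ell$ be a side of a complementary component $V$. A short perpendicular from $V$ to $\ell$ continues to nearby leaves and selects a side there. So $\ell$ belongs to a maximal continuous family $\Sigma$ of sides. By (W2) the family cannot converge to two different leaves. Hence it is parametrized by an open transversal $I(\Sigma)$.

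Let $H$ be the stabilizer of $\Sigma$, with its inner and upper sides. An element of $H$ that fixes a leaf of $I(\Sigma)$ preserves a horizontal, so it is trivial. By H\"older's theorem $H$ is abelian, hence cyclic or trivial.

Fix a small $\theta$. Call a point of a side \emph{wide} if the open inward perpendicular of length $\theta$ misses $\lambda_F$. Every side has wide points, since $V$ contains an ideal triangle on that side. By continuity, the wide points form a compact set modulo $G$, and nearby wide points facing the same way belong to the same family.

So there are finitely many families modulo $G$, and $H$ acts cocompactly on the wide points of $\Sigma$. It follows that $H=\langle g\rangle$ is nontrivial and acts cocompactly on $I(\Sigma)$. Moreover, the wide points lie within a uniform distance of the axis of $g$, and those on any one side form a bounded set.

Beyond this bounded set, the perpendiculars from a given end of $\ell$ all hit one other side within distance $\theta$. That side is therefore asymptotic to $\ell$. This relation is locally constant in the leaf, and symmetric. So the family $\Sigma'$ of the adjacent side has the same transversal and the same stabilizer as $\Sigma$.

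Only finitely many families have wide points near a fundamental segment of the axis of $g$. So the chain of adjacent sides closes up, and $V$ is a finite ideal polygon.
\end{proof}

\begin{prop}\label{p.genuine}
If $\cW$ has no closed horizontal, then $N=\emptyset$ and every leaf meets a wall of $\cW$.
\end{prop}

\begin{proof}
By Lemma \ref{l.polygons}, if $\lambda_F\ne\emptyset$ then its convex hull is $\HH^2$. So $F$ is not partial. It is not a boundary leaf either, since a wall through a boundary leaf enters a slab.

The union of such leaves is therefore open in $\HH^3$, by (W1). It is also closed, because each of its points is at bounded leaf distance from a horizontal. So it is all of $\HH^3$.
\end{proof}

This is all we need for genuine laminations. For foliations the same conclusion takes more work.

\subsection{Foliations with branching}

\begin{prop}\label{p.fol}
If $\Lambda$ is a foliation with two-sided branching, then $\cW$ has a closed horizontal.
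\end{prop}

\begin{proof}
Suppose not. We may assume that $\Lambda$ is transversely oriented. By minimality, all walls of $\cW$ have the same upward direction. We consider only chords and vectors with this upper side. We shall show that no non-separated pair is approached from above.

\smallskip
\emph{Step 1: polygons persist.} We claim that the families of sides satisfy (W1), with $3\delta$ in place of $\delta$.

Let $z\in\Sigma_s$. Suppose that $\Sigma_u$ first reaches distance $3\delta$ at a leaf $u$ within $\eps(\delta)$ of $z$. Take a wall through $\Sigma_u$ if the side has moved inward, and through $\Sigma_s$ if it has moved outward. This wall moves by at most $\delta$. So at the other of the two leaves it lies strictly on the inner side of $\Sigma$. But it starts on the outer side of the polygon and never enters it, a contradiction.

If $I(\Sigma)$ ended at a leaf within $\eps(\delta)$ of $z$, the sides would converge to a horizontal. By (W2) this limit is unique, so it would be invariant under the stabilizer of $\Sigma$. This proves the claim.

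A geodesic of $X$ is a horizontal or a diagonal of a polygon. These geodesics are all $f_1$-proper, for one function $f_1$. Otherwise, by Lemma \ref{l.nonsep}(a) and the claim, two sides of one polygon would continue to two non-separated leaves. This is impossible, since they have the same transversal.

\smallskip
\emph{Step 2: a measure.} Fix $K$. We claim that there is $a$ such that, for every $j$, almost all points of $\cN_j$ on upper chords lie in $D_a$.

Suppose that such a point is behind a cut $\beta$ at distance more than $a$. Its chord contains a point behind $\beta$ at distance $a$. Continue this point one step upward, to a point $x$ at a definite distance from $L$. The chord through $x$ meets $\beta$ on both sides of $x$. By Lemma \ref{l.neck}(b), it does so within a bounded length.

We get an arc of bounded length, at least $a/C$ long, whose ends are within $3K$ of each other. For almost all points this arc is close to a geodesic of $X$. For large $a$ this contradicts $f_1$-properness, and the claim follows.

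Fix $o\in\HH^3$ and a leaf $F$. Take arclength measure on the parts of upper chords that lie within $j$ of $\cC$. Sum the translates of it that lie in $F$, over all $g\in G$ with $d(gp,o)\le r$, and divide by $|S|$. Pass to the limit along the sequence, and then let $j$ increase to infinity.

By the claim and \eqref{e.upper}, the result is uniformly locally finite. It is invariant under the geodesic flow, so it is a measure on the geodesics of $F$. It is $G$-equivariant by \eqref{e.size}. Sum over $K$ with small positive weights, and call the sum $m_F$. It has the following properties.
\begin{itemize}
\item[(m1)] It is supported in $X$, and the geodesics crossing any unit segment have mass at most $1$.
\item[(m2)] The geodesics passing $\delta$-close to a vector of $\lambda_F$ have mass at least $c(\delta)>0$.
\item[(m3)] Let $\mathcal K$ be a compact set of vectors, and $F'$ a leaf slightly above them. Suppose that all continuous rising families of geodesics of $X$ that start in $\mathcal K$ reach $F'$ in a closed set $\mathcal K'$. Then for each neighborhood $U$ of $\mathcal K'$ there is a neighborhood of $\mathcal K$ whose mass, in any leaf, is at most $m_{F'}(U)$.
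\end{itemize}
Property (m2) follows from popularity and compactness. For (m3), continuation is injective on chords, and almost all continuations are close to continuous families in $X$.

\smallskip
\emph{Step 3: no touching.} First, $\lambda_F$ has empty interior. Otherwise there is a short segment whose points all lie on horizontals. In one direction these horizontals spread out to an interval of $S^1(F)$. Far out in that direction, (m2) gives arbitrarily many disjoint sets of geodesics, each of definite mass. All of them cross the segment, contradicting (m1).

Now let $P_u$ be a continuous family of geodesics of $X$, and suppose that $P_t=W_t$ for some $W\in\cW$. We claim that $P_u=W_u$ for all $u$ near $t$.

If not, take $s$ near $t$ with $P_s\ne W_s$. Near a fixed point of $W_t$, a short segment from $W_s$ to $P_s$ meets a polygon. By Step 1 this polygon persists to the leaf $t$. Choose a point $q_u$ in it, depending continuously on $u$, which is next to the side facing $W_s$ and is not separated from that side by any diagonal. Neither $W_u$ nor $P_u$ ever passes through $q_u$. At $u=s$ the point lies between them, so it does at $u=t$, which is absurd.

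In particular, each horizontal lies in only one wall of $\cW$, and the families of sides are walls of $\cW$.

\smallskip
\emph{Step 4: no concentration.} We claim that the mass in (m2) tends to $0$ with $\delta$, uniformly.

Otherwise, for some $c>0$, there is a vector tangent to a wall that is a limit of vectors with arbitrarily small neighborhoods of mass at least $c$. Let $Z$ be the set of all such vectors. It is closed, and invariant under $G$ and the geodesic flow.

By (m3) and Step 3, the horizontals slightly above a vector of $Z$, in its wall, are atoms of mass at least $c$. So $Z$ contains the whole upper part of a wall. By Lemma \ref{l.unbounded} and minimality, it contains all horizontals. Hence every horizontal is an atom of mass at least $c$.

By (m1), a unit segment then meets boundedly many horizontals. So each horizontal has a polygon on both sides, and infinitely many horizontals share each vertex. Near that vertex, arbitrarily many of them cross one unit segment. This is a contradiction.

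\smallskip
\emph{Step 5: close walls stay close downward.} By Lemma \ref{l.polygons}, we can fix $\theta>0$ smaller than every distance between non-adjacent sides of a polygon.

There is $c_1>0$ such that any two horizontals in a leaf at distance exactly $\theta$ are separated by mass at least $c_1$. Otherwise take a limit of such pairs. By (m2), no horizontal crosses the open common perpendicular of the limit pair. So they are non-adjacent sides of a polygon, contrary to the choice of $\theta$.

By (m3) and Step 3, the mass between two walls does not decrease as the leaf moves upward. Suppose that two walls are close enough in some leaf. By Step 4, the mass between them there is less than $c_1$. So their horizontals are at distance less than $\theta$ in every lower leaf that both meet.

\smallskip
\emph{Step 6: no branching below.} Let $A,B$ be non-separated and approached from above. Take a wall through each. Both meet a leaf $F_1$ slightly above $A$ and $B$, and the second wall misses $A$.

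Move along a segment of $F_1$ from the first wall to the second. Meeting $A$ is an open condition on walls, and it holds for all sides of a polygon or for none. So we find a wall $W$ that misses $A$ and is a limit of distinct walls $W^k$ that meet $A$.

Descend from $F_1$ to $A$, and let $F_0$ be the first leaf that $W$ misses. Fix a transversal ending on $F_0$. As $t$ decreases to $F_0$, the horizontal $W_t$ leaves every bounded neighborhood of this transversal, by (W1). Along a subsequence it converges to a point $e\in S^1(F_0)$.

For large $k$, Step 5 shows that $W^k_t$ stays within distance $\theta$ of $W_t$ somewhere. So $e$ is an endpoint of $W^k_{F_0}$. These horizontals are distinct, by Step 3. Take three of them. By (m2), the geodesics between the outer two that end at $e$ have positive mass. Far out towards $e$, they all pass arbitrarily close to one horizontal. This contradicts Step 4.
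\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.proof}

Let $\Lambda$ be genuine, or a foliation with two-sided branching. By Propositions \ref{p.genuine} and \ref{p.fol}, any minimal family $\cW$ arising from a sequence of unbounded defect has a closed horizontal. Let $c$ be one, lying in a wall $W$ and a leaf $A$. Let $h\in G$ translate along $c$, preserving its sides.

Let $W'\in\cW$ be close to $W$ near a point of $c$, and put $\ell=W'_A$. Then $\ell$ crosses neither $c$ nor $h\ell$, and it follows $c$ for more than one period. Hence $\ell=c$, or $\ell$ is asymptotic to $c$ at one end.

\subsection{Spirals}

Suppose that $\ell\ne c$, and call the direction in which it approaches $c$ \emph{forward}. Choose $z\in\ell$ beyond which $\ell$ is very close to $c$. Choose a compact piece of $W'$ around $z$. By popularity, for some $K$ there is a non-negligible set of patches of $\Delta$ that are close to translates of this piece.

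Each patch, say one close to the translate by $g$, contains a chord in the leaf $gA$. Its \emph{ray} is the part of this chord going forward from near $gz$.

\begin{lemma}\label{l.spiral}
For almost all patches, any fixed length of the ray stays close to $gc$. There is no $a$ such that, for every $j$, the first length $j$ of almost every ray lies in $D_a$.
\end{lemma}

\begin{proof}
A geodesic of $X$ in $A$ that is close enough to $\ell$ at $z$ lies between $h^{-1}\ell$ and $h\ell$. So it is forward asymptotic to $c$. This gives the first claim.

Suppose that $a$ exists. Each ray passes near at least $j/C$ net points of $D_a$. Each of these net points is used by boundedly many rays, independently of $j$. Indeed, boundedly many translates of $c$ pass near it. Each translate determines the leaf $gA$, and hence the chord in the sheet of that net point. The start of the ray is then determined, up to bounded error, as the place where the chord is as far from $gc$ as $z$ is from $c$.

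So $D_a$ has at least $c'j|S|$ net points with image in $B(p,r+Cj)$, where $c'>0$ does not depend on $j$. For large $j$ this contradicts \eqref{e.upper}.
\end{proof}

\subsection{Uniformly proper geodesics}

We first prove the theorem for geodesics that do not come back near themselves.

\begin{prop}\label{p.proper}
For each $f$, the $f$-proper segments in non-boundary full leaves are uniform quasigeodesics of $\HH^3$.
\end{prop}

\begin{proof}
It is enough to bound their defects. For then, dividing the hyperbolic geodesic into unit steps and using $f$-properness bounds the length linearly in terms of the distance.

So suppose that the sequence $\gamma$ is $f$-proper, and take $\cW,W,c$ as above. If some wall $W'$ near $W$ has $W'_A\ne c$, then Lemmas \ref{l.proper} and \ref{l.spiral} contradict each other.

Otherwise all walls near $W$ contain $c$. By minimality, every point of $W$ is then within bounded distance in $W$ of a horizontal that is a translate of $c$. By Lemma \ref{l.unbounded}, these horizontals form an infinite discrete sequence in $I(W)$.

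Let $c',c''$ be consecutive ones. The part of $W$ between them lies within bounded distance of $c'\cup c''$. Suppose that they have different axes in $\HH^3$, so that their four ends diverge. Each intermediate horizontal then follows one of these four ends with its right-hand ray. By (W2), a ray that has gone far along one end cannot return. So the end it follows is locally constant in the leaf. This is absurd, since it is an end of $c'$ at the bottom and an end of $c''$ at the top.

So all these translates have the same axis, and $W$ lies within bounded distance of it. This contradicts Lemma \ref{l.unbounded}.
\end{proof}

\subsection{The general case}

Now let $\gamma$ be any sequence of unbounded defect. By (W2) and Proposition \ref{p.proper}, the horizontals of all walls are uniform quasigeodesics. (Those in boundary or partial leaves are at bounded distance from the others.) Orient the horizontals of a wall continuously. Their endpoints $e^\pm(t)\in S^2_\infty$ depend continuously on $t$. Call the wall a \emph{fan} if $e^-$ is constant, and call this point its \emph{apex}.

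There is a popular fan. To see this, take any popular wall. By Lemma \ref{l.unbounded}, one of its endpoint maps is not constant, say $e^+$. Choose $t_0<t<t_1$ so that $e^+(t)$ is not an endpoint of $W_{t_0}$ or of $W_{t_1}$.

Move the base point forward along $W_t$. Larger and larger balls in $W$ about it lie between $W_{t_0}$ and $W_{t_1}$. All horizontals between these two pass through one compact set, which we leave behind. So in the limit all horizontals have the same backward endpoint.

Popular fans form a closed invariant family. Choose a minimal subfamily $\cW$, and take $W,c,A,h$ as above. The apex of $W$ is the backward endpoint $c^-$ of $c$.

There are walls $W'\in\cW$ arbitrarily close to $W$ whose apex is not $c^-$. Otherwise, by minimality, every point of $W$ would be at bounded distance from a translate $gc$ with $gc^-=c^-$. All such translates have the same axis, and this contradicts Lemma \ref{l.unbounded}.

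For such a wall $W'$, the horizontal $\ell=W'_A$ is not backward asymptotic to $c$. So it is forward asymptotic to $c$, and we are in the setting of Lemma \ref{l.spiral}.

It remains to show that the rays have a definite margin. Consider the horizontals of $W$ that pass near the forward ray of $c$. They are uniform quasigeodesics with backward endpoint $c^-$, so they all pass through one compact set. By Lemma \ref{l.unbounded}, their leaves lie strictly above some $t_0\in I(W)$.

Choose $W'$ so close to $W$ that $t_0\in I(W')$, and choose the compact piece of $W'$ so that it reaches down to $t_0$. A patch close to its translate by $g$ consists of upper chords, and includes one in the leaf $gt_0$. So $L$ is not a leaf of $gW$ above $gt_0$.

By (W1), a full leaf passing very close to the forward ray of $gc$ is such a leaf. Hence, for almost all patches, any fixed length of the ray stays at a definite distance $\eta$ from $L$, where $\eta$ does not depend on the length.

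The rays are thus rising paths with margin $\eta$. They start at bounded distance from the core, and almost all of them are regular along any fixed length. By Lemma \ref{l.confine} they stay in one set $D_{a'}$. This contradicts Lemma \ref{l.spiral}.

So the defects are bounded in non-boundary full leaves. By continuity they are bounded in all full leaves. This completes the proof of Theorem \ref{t.main}. \qed

\section{Continuous extension: proof of Theorem \ref{t.ext}}

Suppose first that $\Lambda$ is not genuine. Filling in its complementary regions gives a Reebless foliation that contains all its leaves. If this foliation is $\RR$-covered or has one-sided branching, it has the continuous extension property by Fenley's theorem \cite{Fen2}. In all remaining cases, Theorem \ref{t.main} applies to $\Lambda$ or to the foliation.

We conclude with the criterion of Mitra \cite{Mi}. Fix a leaf $L$ and a point $o\in L$. Suppose that a geodesic segment of $L$ avoids the ball of radius $k$ about $o$ in $L$. Since $L$ is properly embedded, the segment avoids $B(o,k')$ in $\HH^3$, where $k'\to\infty$ as $k\to\infty$. By Theorem \ref{t.main}, the hyperbolic geodesic with the same endpoints avoids $B(o,k'-R_0)$.

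So points of $L$ that are close to one point of $S^1(L)$ are close to each other in $\HH^3\cup S^2_\infty$. Hence the inclusion extends continuously to $L\cup S^1(L)$. The limit set of $L$ is then a continuous image of a circle, so it is locally connected. \qed

\end{document}
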